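\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\e}{\mathrm{e}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{On the bond dimension of Gibbs states and propagators\\ on lattices of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the exponential $\e^{tH}$ of a finite-range Hamiltonian on a $D$-dimensional cubic lattice with $n$ sites is approximated, with global relative error $\varepsilon$, by a projected entangled pair operator of bond dimension $\exp\big((\log(n/\varepsilon))^{1/(D+1)+o(1)}\big)$ for fixed $t$. We also show that the exponent $1/(D+1)$ cannot be lowered. In particular, bond dimension $n^{o(1)}$ suffices for Gibbs states at any fixed temperature in any dimension, which answers a question of Kuwahara, Alhambra and Anshu. The construction starts from a composition method of very high order with complex coefficients, and folds its time direction into the lattice.
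\end{abstract}

\noindent AMS numbers: 82B10, 15A69, 65L05, 81P40

\section{Introduction}

This paper deals with tensor network approximations of the exponential of a local Hamiltonian. We place a copy of $\C^d$ at each of the $n=\ell^D$ sites of $\Lambda=\{1,\dots,\ell\}^D$, and measure distances in the maximum norm. By a \emph{local Hamiltonian} we mean a matrix
\begin{equation}\label{ham}
 H=\sum_{x\in\Lambda}H_x,\qquad H_x=H_x^\dagger,\qquad \|H_x\|\le1,
\end{equation}
where $H_x$ acts on the set $N(x)$ of sites within a fixed integer distance $\kappa\ge1$ of $x$. For imaginary $t$ the matrix $\e^{tH}$ is the propagator, and for $t=-\beta$ it gives the Gibbs state $\rho_\beta=\e^{-\beta H}/\tr\e^{-\beta H}$.

Let $\mathcal E$ be the set of nearest-neighbor edges of $\Lambda$. A \emph{projected entangled pair operator} (PEPO) of \emph{bond dimension} $\chi$ is a matrix
\begin{equation}\label{pepo}
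 X=\sum_{\lambda:\,\mathcal E\to\{1,\dots,\chi\}}\ \bigotimes_{x\in\Lambda}A_x(\lambda),
\end{equation}
where the $d\times d$ matrix $A_x(\lambda)$ depends only on the values of $\lambda$ on the edges at $x$. We ask how large $\chi$ must be for (\ref{pepo}) to approximate $\e^{tH}$ with relative error $\varepsilon$. The natural variable is $L=\log(n/\varepsilon)$.

For Gibbs states, Hastings \cite{hastings} obtained $\log\chi=\Oh(\beta L^D)$ by a cluster expansion (see also \cite{kliesch}). Moln\'ar, Schuch, Verstraete and Cirac \cite{molnar} reduced this to $\log\chi=\Oh(\beta L)$, a bond dimension polynomial in $n/\varepsilon$. On a chain much less is needed: Kuwahara, Alhambra and Anshu \cite{kaa} proved that $\log\chi$ can be taken of order $\beta^{2/3}+\sqrt{\beta L}$, up to logarithms. They conjectured that the bond dimension is also sublinear for $D\ge2$, and singled this out as a main open problem \cite[Section III]{kaa}.

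To our knowledge, the bound of \cite{molnar} has remained the best one for $D\ge2$. Bounds independent of $n$ are known when only local observables have to be reproduced \cite{ac}. Recent work gives polynomial bond dimension for certain ground states \cite{ct,oai}, and a lower bound on chains when $\beta$ grows like $\log(1/\varepsilon)$ \cite{kuwahara}.

Our aim is to solve this problem and to find the true exponent of $L$. Proposition \ref{upper} states that, for every $D$ and every $t\in\C$, one can achieve
\begin{equation}\label{main}
 \log\chi\le C\,w\log^2w,\qquad w=1+|t|+L^{1/(D+1)} .
\end{equation}
Proposition \ref{lower} shows that $\log\chi\ge c\,(L/\log L)^{1/(D+1)}$ is necessary for some nearest-neighbor Hamiltonians, at every fixed $\beta>0$ and at every fixed nonzero time. For propagators the linear dependence on $|t|$ is necessary too. Table \ref{tab} collects the bounds. Notice that the required bond dimension \emph{decreases} with the dimension of the lattice.

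\begin{table}[ht]
\begin{center}
\begin{tabular}{|l|c|c|}\hline
 Reference & Dimension & $\log\chi$ \\ \hline\hline
 \cite{hastings} & any $D$ & $\Oh(\beta L^D)$\\
 \cite{molnar} & any $D$ & $\Oh(\beta L)$\\
 \cite{kaa} & $D=1$ & $\tilde\Oh(\beta^{2/3}+\sqrt{\beta L})$\\ \hline
 Proposition \ref{upper} & any $D$ & $\tilde\Oh(\beta+L^{1/(D+1)})$\\
 Proposition \ref{lower} & any $D$ & at least $c\,(L/\log L)^{1/(D+1)}$\\ \hline
\end{tabular}
\end{center}
\caption{\small Bond dimension needed to approximate $\rho_\beta$ within $\varepsilon$ in trace norm, for $\beta\ge1$. The tilde hides logarithmic factors.}
\label{tab}
\end{table}

As in \cite{molnar}, we expand a splitting method and record on the bonds the stages at which the terms $H_x$ act. A method of fixed order needs a number of stages that is a power of $n/\varepsilon$, so a single such record already makes $\chi$ polynomial. Extrapolation attains high order cheaply, but it produces a linear combination of products, and our error estimate on a large lattice needs a single product.

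Here we use an idea from the work of Blanes, Casas, Chartier and Escorihuela-Tom\`as on compositions with complex coefficients \cite{bcce}, which builds on \cite{bcr}. They observe that the average of a composition of order $p$ and its conjugate coincides up to order $2p+1$ with an element of the group, because the errors combine linearly in that range. We apply this observation to extrapolation, and use complex coefficients to write the group element as a new composition. The order doubles each time this is done (Section \ref{sec.comp}). Shorter product formulas with real coefficients have recently been found by Murota, Dai and Koczor \cite{mdk} for unitary evolution, and we claim no improvement on their length. We need complex times and non-Hermitian terms, which the doubling argument covers directly.

The second ingredient is geometric (Section \ref{sec.fold}). The expansion contains terms in which about $L$ factors accumulate at one place. We spread these factors over a cube of side $L^{1/(D+1)}$, so that each edge carries only about $L^{1/(D+1)}$ records. The choice of good cuts by averaging goes back, for chains, to \cite{aklv}, and the recursive placement follows the separator method of circuit layout \cite{bl}. The additional difficulty is that the placement depends on the term, whereas one fixed network must produce every term exactly once.

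Throughout we assume
\begin{equation}\label{range}
 \e^{-n}\le\varepsilon\le 1/5,\qquad\text{so that}\qquad 2<L\le 2n\le\ell^{D+1}.
\end{equation}
We write $\|\cdot\|_q$ for the Schatten norms and $\|\cdot\|=\|\cdot\|_\infty$. Unless stated otherwise, constants depend only on $D$, $d$ and $\kappa$. The symbol $\Oh(h^k)$ denotes a power series divisible by $h^k$.

\section{Compositions with complex coefficients of very high order}
\label{sec.comp}

\subsection{From linear combinations to compositions}

Let $S(h)=I+hH+\Oh(h^2)$ be a matrix power series with $S(h)S(-h)=I$. We say that the composition
\[
 \Psi(h)=S(\alpha_sh)\cdots S(\alpha_1h),\qquad\alpha_j\in\C,
\]
has order $p$ if $\Psi(h)=\e^{hH}+\Oh(h^{p+1})$ for every such $S$, whatever the matrix $H$. Products, inverses and complex rescalings of compositions are again compositions.

\begin{lemma}\label{double}
Let $\Psi$ have order $p\ge1$, with $s$ stages and $|\alpha_j|\le a$. Then there is a composition of order $m=2p+1$ with at most $(m+1)^3s$ stages and coefficients of modulus at most $60a$.
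\end{lemma}

\begin{proof}
Put $\Psi_k(h)=\Psi(h/k)^k=\exp\big(k\log\Psi(h/k)\big)$. For $j\ge1$, the coefficient of $h^j$ in $\Psi_k$ is a polynomial in $1/k$ of degree less than $j$, with constant term $H^j/j!$. The weights
\[
 c_k=\frac{(-1)^{m-k}k^m}{k!\,(m-k)!},\qquad k=1,\dots,m,
\]
satisfy $|c_k|\le(2\e)^m$. By the formula for the $m$-th finite difference of a power, $\sum_kc_k=1$ and $\sum_kc_kk^{-j}=0$ for $0<j<m$. Therefore
\begin{equation}\label{extrap}
 \sum_{k=1}^mc_k\Psi_k(h)=\e^{hH}+\Oh(h^{m+1}).
\end{equation}

Consider the compositions $\Omega_k(h)=\Psi_k(h)\Psi(h)^{-1}=I+E_k(h)$, where $E_k(h)=\Oh(h^{p+1})$. Newton's identities and the fundamental theorem of algebra provide numbers $\zeta_{k,1},\dots,\zeta_{k,m}\in\C$ with
\[
 \sum_{i=1}^m\zeta_{k,i}^{\,j}=\begin{cases}0,&1\le j\le p,\\ c_k,&p<j\le m.\end{cases}
\]
(Prescribing power sums is a known device in approximation theory \cite{danchenko}.) The $j$-th power sum has modulus at most $(2\e)^{2j}$. By Newton's identities and induction, the same bound holds for the $j$-th elementary symmetric function. Hence $|\zeta_{k,i}|\le2(2\e)^2<60$.

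By construction, $\sum_iE_k(\zeta_{k,i}h)=c_kE_k(h)+\Oh(h^{m+1})$. A product of two error terms is $\Oh(h^{2p+2})=\Oh(h^{m+1})$. Thus, with the factors in any order,
\[
 \Big(\prod_{k=1}^m\prod_{i=1}^m\Omega_k(\zeta_{k,i}h)\Big)\Psi(h)
 =\Big(I+\sum_kc_kE_k(h)\Big)\Psi(h)+\Oh(h^{m+1})
 =\sum_kc_k\Psi_k(h)+\Oh(h^{m+1}).
\]
By (\ref{extrap}), the left-hand side has order $m$. It consists of $1+m^2(m+3)/2\le(m+1)^3$ rescaled copies of $\Psi^{\pm1}$.
\end{proof}

\begin{proposition}\label{highorder}
For every $p\ge1$ there is a composition of order $p$ with
\[
 s+\sum_j|\alpha_j|\le\exp\big(C\log^2(2p)\big).
\]
\end{proposition}

\begin{proof}
Start from $S$, regarded as a method of order 1. Applying Lemma \ref{double} $j-1$ times gives order $2^j-1$, with at most $2^{3j^2}$ stages and coefficients bounded by $60^j$. Take $j=\lceil\log_2(p+1)\rceil$.
\end{proof}

\subsection{The error on a lattice}

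Split $\Lambda$ into the $\Gamma=(2\kappa+1)^D$ congruence classes $\Lambda_c$ modulo $2\kappa+1$, and put $H^{(c)}=\sum_{x\in\Lambda_c}H_x$. The sets $N(x)$ within one class are disjoint. From now on the basic scheme is the Strang splitting
\[
 S(h)=\e^{hH^{(1)}/2}\cdots\e^{hH^{(\Gamma)}/2}\,\e^{hH^{(\Gamma)}/2}\cdots\e^{hH^{(1)}/2}.
\]
The next lemma is a commutator bound in the spirit of \cite{cstwz}, with explicit dependence on the order.

\begin{lemma}\label{local}
Let the $H_x$ act on $N(x)$ and satisfy $\|H_x\|\le2$; they need not be Hermitian. Let $\Psi$ have order $p$, and set $A=1+\Gamma\sum_j|\alpha_j|$, $g=(4\kappa+1)^D$ and $h_0=1/(16gA)$. Then, for complex $h$ with $|h|\le h_0$,
\[
 \Psi(h)=\e^{hH}W(h),\qquad\|W(h)-I\|\le\exp(n2^{-p})-1 .
\]
\end{lemma}

\begin{proof}
The matrix $W(h)=\e^{-hH}\Psi(h)$ is a product of factors $\e^{h\gamma_jG_j}$, where $\sum_j|\gamma_j|=A$ and each $G_j$ is a sum of some of the $H_x$. Hence $F(h)=W'(h)W(h)^{-1}$ is the sum of the matrices $\gamma_jG_j$, each conjugated by the factors to its left.

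Each set $N(x)$ meets at most $g$ sets $N(x')$. A $k$-fold commutator of $H_x$ with any of the $G_j$ is therefore a sum of at most $k!\,g^k$ nested commutators of single terms, each of norm at most $2\cdot4^k$. Expanding the conjugations, we see that each conjugate of $H_x$ has norm at most
\[
 \sum_{k\ge0}\frac{(A|h|)^k}{k!}\,2\,k!\,(4g)^k\le4\qquad\text{for }|h|\le2h_0 .
\]
So $\|F(h)\|\le4An$ on this disc. Since $F$ is analytic and $F(h)=\Oh(h^p)$, the Schwarz lemma gives $\|F(h)\|\le4An2^{-p}$ for $|h|\le h_0$. Now integrate $W'=FW$ along a ray and use $4Ah_0\le1$.
\end{proof}

\subsection{Truncation}

Several steps of a composition form a product of \emph{layers},
\begin{equation}\label{layers}
 U=\e^{\tau_MH^{(c_M)}}\cdots\e^{\tau_1H^{(c_1)}}
 =\sum_k\ \prod_{j=M}^{1}\ \prod_{x\in\Lambda_{c_j}}\frac{(\tau_jH_x)^{k(x,j)}}{k(x,j)!},
\end{equation}
where the $k(x,j)$ run over the nonnegative integers.

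\begin{definition}\label{cells}
Let $B\le\ell$ be a power of two. Cut $\{1,\dots,\ell\}$ into intervals with lengths in $[B,2B)$, and call their $D$-fold products \emph{cells}. The \emph{load} of a cell $Q$ in a term of (\ref{layers}) is $\sum_j\sum_{x\in Q}k(x,j)$. We denote by $U_K$ the sum of the terms in which every cell has load at most $K$.
\end{definition}

To estimate the truncation error we use H\"older's inequality and inclusion--exclusion, following \cite{molnar}, but with cells in place of single edges.

\begin{proposition}\label{trunc}
Let $H$ be a local Hamiltonian and $t\in\C$. Let $w$ be as in (\ref{main}), and let $B$ be the largest power of two not exceeding $L^{1/(D+1)}$. There are a product (\ref{layers}) with $\log M\le C\log^2w$ and an integer $\nu$ with $w\le\nu\le Cw$ such that, for $K=\nu B^D$,
\[
 \|U_K-\e^{tH}\|_q\le\frac{\varepsilon}{10}\,\|\e^{tH}\|_q,\qquad1\le q\le\infty .
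\]
\end{proposition}

\begin{proof}
By (\ref{range}), $1\le B\le\ell$. Take $\Psi$ from Proposition \ref{highorder}, and set $R=1+\lfloor|t|/h_0\rfloor$, $h=t/R$ and $U=\Psi(h)^R$. We have $R\le(1+|t|)\exp(C\log^2(2p))$. So the choice $p=\lceil C'(L+\log(1+|t|))\rceil$, with $C'$ large, ensures
\[
 \eta:=nR\,2^{-p}\le\varepsilon/100 .
\]
Since $p\le Cw^{D+1}$, the number of layers $M=2\Gamma sR$ satisfies $\log M\le C\log^2w$.

As $H$ is Hermitian, $\|\e^{zH/k}\|_{kq}^k=\|\e^{zH}\|_q$ for all $z\in\C$ and $k\ge1$. Expand $U=(\e^{hH}W)^R$ in powers of $W-I$ and apply H\"older's inequality \cite{bhatia} to each term. With Lemma \ref{local}, this gives
\begin{equation}\label{err1}
 \|U-\e^{tH}\|_q\le(\e^\eta-1)\|\e^{tH}\|_q .
\end{equation}
Applied to the Lie product formula, the same inequality gives $\|\e^{h(H+V)}\|_{Rq}\le\e^{|h|\|V\|}\|\e^{hH}\|_{Rq}$ for every matrix $V$.

Let $\mathcal Q$ be a set of cells. Replace $H_x$ by $z_QH_x$ whenever $x\in Q\in\mathcal Q$, and call the resulting product $U(z)$. It is an entire function of $z$, and the exponent of $z_Q$ in each term is the load of $Q$. When all $|z_Q|=2$, Lemma \ref{local} still applies, and $H$ has changed by a matrix of norm at most $3(2B)^D|\mathcal Q|$. Hence
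\[
 \|U(z)\|_q\le\e^\eta\,\e^{3|t|(2B)^D|\mathcal Q|}\,\|\e^{tH}\|_q .
\]
Let $T_{\mathcal Q}$ be the sum of the terms of (\ref{layers}) in which all cells of $\mathcal Q$ have load greater than $K$. Cauchy's estimates and $\sum_{k>K}2^{-k}=2^{-K}$ yield
\[
 \|T_{\mathcal Q}\|_q\le\e^\eta\,\xi^{|\mathcal Q|}\,\|\e^{tH}\|_q,\qquad\xi=2^{-K}\e^{3|t|(2B)^D}.
\]
Since $L<(2B)^{D+1}\le2^{D+1}wB^D$, the choice $\nu=\lceil C''w\rceil$ with $C''$ large gives $n\xi\le\varepsilon/100$.

Finally, $U_K=\sum_{\mathcal Q}(-1)^{|\mathcal Q|}T_{\mathcal Q}$ and $T_\emptyset=U$. Together with (\ref{err1}), this bounds the relative error by $\e^\eta(1+\xi)^n-1\le\e^{\varepsilon/50}-1\le\varepsilon/10$.
\end{proof}

\section{Folding a truncated composition into the lattice}
\label{sec.fold}

If every factor of $U_K$ is recorded at the place where it acts, an edge may have to carry $K=\nu B^D$ records. In this section we remove the factor $B^D$.

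\begin{proposition}\label{fold}
Let $B\le\ell$ be a power of two, let $\nu\ge\max(B,2)$ be an integer, and let $K=\nu B^D$. For any product (\ref{layers}), the matrix $U_K$ is exactly a PEPO with
\[
 \log\chi\le C\nu\log(M\nu).
\]
\end{proposition}

We first write $U_K$ as a sum over combinatorial objects, called histories. We then define a unique placement of each history on the lattice. Lastly, we show that correctly placed histories can be recognized with little communication between neighbors.

\subsection{Histories}

A \emph{vertex} is a pair $(x,j)$, with \emph{position} $x$ and \emph{time} $j$, of one of two kinds. An inner vertex has $1\le j\le M$ and $x\in\Lambda_{c_j}$, and acts on $N(x)$. A terminal vertex has $j\in\{0,M+1\}$ and $x\in\Lambda$, and acts on $x$ alone.

A \emph{wire on the site $y$} is a quadruple $(y,v,v',\sigma)$. Here $v$ and $v'$ are vertices acting on $y$, the time of $v$ is smaller than that of $v'$, and $\sigma\in\{1,\dots,d\}$ is the \emph{index}. The wire leaves $v$ and enters $v'$. The positions of its ends are at most $2\kappa$ apart.

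We use two kinds of records.
\begin{itemize}
\item A \emph{gate} consists of an inner vertex $v=(x,j)$, an integer $1\le k\le K$ and, for each $y\in N(x)$, one wire on $y$ entering $v$ and one leaving $v$. Its \emph{weight} is the entry of $(\tau_jH_x)^k/k!$ whose column is given by the entering indices and whose row is given by the leaving ones. A gate has at most $2\Gamma$ wires.
\item A \emph{terminal record at $y$} consists of a wire leaving $(y,0)$, with index $\sigma$, and a wire entering $(y,M+1)$, with index $\sigma'$. The two may coincide. Its \emph{matrix} is $|\sigma'\rangle\langle\sigma|$.
\end{itemize}
A record issues the \emph{token} $(\omega,\mathrm{out})$ for each of its leaving wires $\omega$, and the token $(\omega,\mathrm{in})$ for each of its entering wires. These two tokens of a wire are called \emph{opposite}.

\begin{definition}
A \emph{history} consists of one terminal record at each site and a finite multiset of gates, such that all their tokens can be grouped into opposite pairs. It is \emph{admissible} if, for each cell, the integers $k$ of the gates with position in that cell add up to at most $K$.
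\end{definition}

In a history, the wires on a site $y$ form an integer flow of value one from $(y,0)$ to $(y,M+1)$ in an acyclic graph. They therefore form a single path, which visits the gates acting on $y$ in order of time. In particular, no two gates have the same vertex.

A history is thus the same thing as a term of (\ref{layers}) with all $k(x,j)\le K$, together with an index on each wire. Summing over the indices carries out the matrix products, so that
\begin{equation}\label{histsum}
 U_K=\sum_{\text{admissible histories}}\Big(\prod_{\text{gates}}\text{weight}\Big)\bigotimes_{y\in\Lambda}\big(\text{matrix of the terminal record at }y\big).
\end{equation}
For a set $V$ of gates of a history, $\partial V$ denotes the set of wires with exactly one end in $V$.

\subsection{The layout of a history}
\label{sec.layout}

The cube of side $B$ at the lowest corner of a cell is its \emph{workspace}, or its box of level 0. A box of level $i$ is halved along the axis $1+(i\bmod D)$ into two boxes of level $i+1$. It has $B^D2^{-i}$ sites, and the boxes of level $i_*=D\log_2B$ are single sites. Put
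\[
 \theta=2^{1-1/(2D^2)},\qquad a_i=C_1K\theta^{-i},\qquad b_i=C_2\frac KB\,\theta^{-iD/(D+1)},\qquad m_i=\big\lceil a_i^{1/(D+1)}\big\rceil,
\]
where $C_1,C_2\ge1$ will be fixed below. Since $\theta<2$ and $K\ge B^{D+1}$, we have for $i\le i_*$
\begin{equation}\label{ab}
 a_i\ge C_1,\qquad1\le a_i^{D/(D+1)}\le(C_1/C_2)\,b_i .
\end{equation}
Given an admissible history, we assign a set $V_P$ of gates to each box $P$ by the following two rules.

\paragraph{Rule 1 (workspaces).}
For a cell $Q$ and $r\in\{0,\dots,B-1\}$, let $f_Q(r)$ count the gates whose position $x$ satisfies $|\dist(x,Q)-r|\le2\kappa$. Let $r_Q$ be the least minimizer of $f_Q$. A gate with position $x$ is assigned to the workspace of the first cell $Q$, in lexicographic order, such that $\dist(x,Q)\le r_Q$.

\paragraph{Rule 2 (halving).}
Let $P$ be a box of level $i<i_*$ in the cell $Q$. For $u\in\{0,\dots,m_i-1\}$, let $f_P(u)$ count the gates of $V_P$ whose position has a coordinate congruent modulo $m_i$ to one of $u-2\kappa,\dots,u+2\kappa$. Let $u_P$ be the least minimizer of $f_P$. Tile $\mathbb Z^D$ by cubes of side $m_i$ with lowest corners in $(u_P,\dots,u_P)+m_i\mathbb Z^D$.

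List all inner vertices with position within distance $B$ of $Q$, ordered first by tile, then by time, then by position. Give each gate of $V_P$ the \emph{mass}
\[
 \frac1{a_i}+\frac{\text{number of its wires in }\partial V_P}{b_i}.
\]
Take the longest initial segment of the list whose gates in $V_P$ have total mass at most $1/2$. These gates are assigned to the first half of $P$, and the rest of $V_P$ to the second half.

\medskip
After $i_*$ halvings, each gate has been assigned to one site. We call this assignment the \emph{layout} of the history.

\begin{lemma}\label{layout}
If $C_1$ and then $C_2$ are chosen large enough, every box $P$ of level $i$ satisfies
\begin{equation}\label{inv}
 \frac{|V_P|}{a_i}+\frac{|\partial V_P|}{b_i}\le1 .
\end{equation}
\end{lemma}

\begin{proof}
The implied constants in this proof do not depend on $C_1$ or $C_2$.

Let $P$ be the workspace of $Q$. There are $\Oh(K)$ gates within distance $B+2\kappa$ of $Q$, and each is counted by $f_Q(r)$ for at most $4\kappa+1$ values of $r$. Hence $|V_P|=\Oh(K)$ and $f_Q(r_Q)=\Oh(K/B)$.

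Suppose a wire joins gates assigned to two different cells, and let $Q'$ be the earlier of these cells. One end is within distance $r_{Q'}$ of $Q'$ and the other is not, so both are counted by $f_{Q'}(r_{Q'})$. Only $\Oh(1)$ cells $Q'$ occur in this way for the wires of $\partial V_P$. The other wires of $\partial V_P$ end at terminal vertices, and there are $\Oh(B^D)$ of them. Altogether $|\partial V_P|=\Oh(K/B)$, which gives (\ref{inv}) at level 0.

Assume now (\ref{inv}) for a box $P$ of level $i<i_*$. We count the wires between the two parts of $V_P$. If the ends of such a wire lie in different tiles, they are counted by $f_P(u_P)$, and averaging over $u$ gives $f_P(u_P)\le D(4\kappa+1)a_i/m_i$.

Otherwise both ends lie in the one tile that the initial segment divides. The list is ordered by time within that tile, and the wires on a site form a path of increasing times. So there is at most one such wire on each site, and at most $(m_i+2\kappa)^D$ in all. The number of wires between the two parts is therefore at most $C_3a_i^{D/(D+1)}$, with $C_3$ independent of $C_1$ and $C_2$.

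The total mass of $V_P$ is the left-hand side of (\ref{inv}). Each part thus has mass at most $1/2+1/a_i+2\Gamma/b_i$. We have $a_{i+1}=a_i/\theta$ and $b_{i+1}\ge b_i/\theta$. Using (\ref{ab}), we find for either half $P'$ of $P$
\[
 \frac{|V_{P'}|}{a_{i+1}}+\frac{|\partial V_{P'}|}{b_{i+1}}
 \le\theta\Big(\frac12+\frac1{C_1}+(2\Gamma+C_3)\frac{C_1}{C_2}\Big).
\]
Since $\theta<2$, this is at most 1 for suitable $C_1$ and $C_2$.
\end{proof}

\subsection{Protocols and tensor networks}

Suppose each site holds an input from a finite set. A \emph{protocol} is a fixed finite sequence of transmissions. In each of them a prescribed site sends one bit to a prescribed neighbor, and this bit is a function of the sender's input and of the bits it has received so far. At the end, each site outputs a $d\times d$ matrix that depends on its input and on the bits received. Local computation is unrestricted.

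The next statement is the rectangle property of communication complexity \cite{kn}.

\begin{lemma}\label{protocol}
If each edge carries at most $b$ bits, then the sum over all inputs of the tensor product of the outputs is a PEPO with $\chi\le2^b$.
\end{lemma}

\begin{proof}
Let $\lambda$ list a possible value for every transmitted bit, edge by edge. Call an input at $x$ consistent with $\lambda$ if, on receiving the incoming bits listed in $\lambda$, the site would send the outgoing bits listed in $\lambda$. Let $A_x(\lambda)$ be the sum of the corresponding outputs over the consistent inputs at $x$. By induction along the sequence of transmissions, each choice of all the inputs is consistent at every site with exactly one $\lambda$, that of the actual run. So (\ref{pepo}) is the required sum.
\end{proof}

We use two subroutines. The first is a \emph{counter}: integers held by the sites of a rectangular region are added along a spanning tree, and the sum is sent back to all these sites. For sums of size $\nu^{\Oh(1)}$, this costs $\Oh(\log\nu)$ bits per edge. The second is sorting on a mesh, as in \cite{tk}.

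\begin{lemma}\label{sort}
Let each site of a box of level $i$ have $c$ slots, where $c$ is a power of two, and let each slot hold a word of fixed length. The words can be sorted by a protocol that sends $\Oh(cB2^{-i/D})$ words over each edge of the box.
\end{lemma}

\begin{proof}
Number the slots in binary. Let the most significant bits record the successive halvings, and the last ones the slot within the site. Batcher's bitonic network \cite{batcher} works in phases $1,2,\dots$, one for each bit. Phase $k$ has one round for each of the $k$ least significant bits, and this round compares the pairs of slots that differ only in that bit.

The $j$-th most significant bit is therefore used in $j$ rounds. Changing it moves a word along one axis by at most $B2^{-(i+j)/D}$. Such a round sends at most $2cB2^{-(i+j)/D}$ words over an edge, and $\sum_jj2^{-j/D}<\infty$.
\end{proof}

A fixed permutation of the slots can be carried out in the same way, by attaching its destination to each word.

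\subsection{Proof of Proposition \ref{fold}}

The input of a site consists of a terminal record at that site and a multiset of gates. A site in the workspace of a cell $Q$ may hold up to $a_0$ gates, with positions within distance $B$ of $Q$. The other sites hold no gates. By Lemma \ref{layout}, every admissible history, placed according to its layout, is a possible input.

In the protocol below a site may \emph{reject}. It then keeps to the schedule with dummy messages, and outputs the zero matrix. A site that does not reject outputs the matrix of its terminal record, multiplied by the weights of the gates it holds.

Since $B\le\nu$, all the counts that occur are of size $\nu^{\Oh(1)}$. Positions are transmitted relative to a nearby cell. A token or a blank, together with a slot number, thus takes $\Oh(\log(M\nu))$ bits.

\paragraph{Step 1: loads and Rule 1.}
For each cell $Q$, use counters on the union of the cells within distance $2B+2\kappa$ of $Q$ to compute the load of $Q$ and the $B$ numbers $f_Q(r)$. Reject if the load exceeds $K$. The sites of this union now know $r_Q$. A site rejects if Rule 1 assigns one of its gates to another workspace. Each edge lies in $\Oh(1)$ such unions, so the cost is $\Oh(B\log\nu)$ bits per edge.

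\paragraph{Step 2: Rule 2.}
For $i=0,\dots,i_*-1$, every box $P$ of level $i$ applies Rule 2 to the gates that it holds. It finds $u_P$ with $m_i$ counters.

Whether a gate belongs to $V_P$ is determined by its vertex, by the nearby radii $r_Q$, and by the shifts and initial segments chosen in the larger boxes containing $P$. The sites of $P$ already know these parameters. A wire names both of its ends, so each site can compute the masses of its own gates.

The initial segment is then found by binary search in a list of $\Oh(MB^D)$ vertices. Each stage of the search takes two counters, one for gates and one for wires. A site rejects if one of its gates belongs to the other half of $P$.

Since $K\le\nu^{D+1}$ and $\theta>1$, we have $\sum_im_i=\Oh(\nu)$. The cost per edge is
\[
 \Oh\big(\nu\log\nu+i_*\log(M\nu)\log\nu\big)=\Oh\big(\nu\log(M\nu)\big).
\]

\paragraph{Step 3: wires inside a workspace.}
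Each site erases opposite pairs among the tokens of its own gates, and rejects if more than $b_{i_*}$ tokens remain. Then, for $i=i_*-1,\dots,0$, every box $P$ of level $i$ performs two operations.
\begin{itemize}
\item[(i)] It sorts its tokens by wire, with ``out'' before ``in'' and blanks last. Two cyclic shifts show each token its neighbors in this order. Adjacent opposite pairs are replaced by blanks.
\item[(ii)] It sorts again, and rejects if there is a token beyond the first $\lfloor b_i\rfloor$ slots. A fixed permutation distributes the contents of these slots evenly, at most $\lceil b_i/|P|\rceil$ to a site.
\end{itemize}
At level $i$ it suffices to have $\Oh(1+b_i2^i/B^D)$ slots per site. By Lemma \ref{sort}, the number of words sent over an edge at this level is
\[
 \Oh\Big(B2^{-i/D}+\nu\,2^{i(1-1/D)}\theta^{-iD/(D+1)}\Big)=\Oh\Big(\nu\,2^{-i/(2D(D+1))}\Big).
\]
The sum over all levels is $\Oh(\nu)$ words.

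\paragraph{Step 4: the remaining wires.}
Each workspace site now holds $\Oh(\nu/B)$ tokens. A copy of the array of tokens in each workspace is translated to the workspace of every cell within distance $B+\kappa$ of its own cell. The tokens of the terminal records of a cell are also brought into its workspace, by at most $2^D$ translations. All these translations have length $\Oh(B)$. Performed one axis at a time, they send $\Oh(\nu)$ words over each edge.

Each workspace keeps only the tokens of wires on sites of its own cell, so that every token is kept exactly once. It performs operation (i) once more, and rejects if any token remains. This again costs $\Oh(\nu)$ words per edge.

\paragraph{Correctness.}
Suppose that no site rejects. In Steps 3 and 4 all tokens have been erased in opposite pairs, so the union of the inputs is a history. By Step 1 it is admissible, and its gates are in the workspaces given by Rule 1. By Step 2 and induction on the level, each box $P$ holds exactly $V_P$. Hence the history is placed according to its layout.

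Conversely, let the input be an admissible history placed according to its layout. Then Steps 1 and 2 do not reject. Each wire of the history has exactly two tokens, so in Step 3 the tokens left in a box $P$ correspond to the wires of $\partial V_P$. By Lemma \ref{layout} there are at most $b_i$ of them. In Step 4 all remaining tokens are erased, and no site rejects.

The inputs that no site rejects are therefore in bijection with the admissible histories. By (\ref{histsum}), the sum over all inputs of the tensor product of the outputs is $U_K$. Each edge carries $\Oh(\nu\log(M\nu))$ bits, and Lemma \ref{protocol} completes the proof. \qed

\section{Gibbs states and propagators}

We can now establish the upper bound announced in the introduction.

\begin{proposition}\label{upper}
Let $H$ be a local Hamiltonian (\ref{ham}) in dimension $D\ge1$, let $t\in\C$ and $\e^{-n}\le\varepsilon\le1/5$, and put $w=1+|t|+(\log(n/\varepsilon))^{1/(D+1)}$. The following statements hold with $C=C(D,d,\kappa)$.
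\begin{itemize}
\item[(a)] There is a PEPO $X$ with $\log\chi\le Cw\log^2w$ such that
\[
 \|X-\e^{tH}\|_q\le\varepsilon\,\|\e^{tH}\|_q\qquad\text{for all }1\le q\le\infty .
\]
\item[(b)] If $t=-\beta\le0$, there is a density matrix $\tilde\rho=YY^\dagger$ with $\|\tilde\rho-\rho_\beta\|_1\le\varepsilon$, such that both $Y$ and $\tilde\rho$ are PEPOs with $\log\chi\le Cw\log^2w$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Take $X=U_K$ from Proposition \ref{trunc}. Since $\nu\ge w\ge\max(B,2)$, Proposition \ref{fold} applies, and $\nu\log(M\nu)\le Cw\log^2w$.

(b) Carry out the same construction with $-\beta/2$ in place of $t$, and put $Y=U_K/\|U_K\|_2$. The relative error of $U_K$ is at most $\varepsilon/10$, so $\|Y-\rho_\beta^{1/2}\|_2\le\varepsilon/5$. H\"older's inequality gives $\|YY^\dagger-\rho_\beta\|_1\le2\varepsilon/5$. The bond dimension of $YY^\dagger$ is at most the square of that of $Y$.
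\end{proof}

For fixed $\beta$ and $\varepsilon=n^{-\Oh(1)}$, the bond dimension is thus smaller than any power of $n$. On the square lattice, for instance, it is $\exp\big(\Oh((\log n)^{1/3}(\log\log n)^2)\big)$. It remains $n^{o(1)}$ as long as $\beta=o(\log n/(\log\log n)^2)$.

\begin{remark}
For real $h$ one has $S(\alpha h)^\dagger=S(\bar\alpha h)$. Before truncation, the matrix $UU^\dagger$ in part (b) is therefore a symmetric-conjugate composition in the sense of \cite{bcce}. This arrangement makes the approximation positive in spite of the complex coefficients.
\end{remark}

\section{Optimality}

\subsection{Example: parallel spin chains}

We take $d=2$ and use the mirror-inverting chain of \cite{acde}. It has $2r$ qubits and the Hamiltonian
\begin{equation}\label{chain}
 \frac{\mu}{r}\sum_{j=1}^{2r-1}\sqrt{j(2r-j)}\;\big(|10\rangle\langle01|+|01\rangle\langle10|\big)_{j,j+1},\qquad0<\mu\le1,
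\end{equation}
whose terms have norm at most 1. A \emph{block} is a box of size $2r\times r\times\dots\times r$ filled with $r^{D-1}$ uncoupled copies of this chain. Its left and right halves are cubes of side $r$. Let $Z$ be the exponential of $t$ times the Hamiltonian of a block.

\begin{lemma}\label{block}
Let $\mu=1$ and $t\ne0$, and let $r$ be large enough in terms of $t$. Every matrix $Z'$ of operator Schmidt rank less than $2^{r^D}$ between the two halves satisfies
\[
 \|Z-Z'\|_2\ge\delta\,\|Z\|_1,\qquad\delta=r^{-2r^{D+1}}.
\]
\end{lemma}

\begin{proof}
Identify the basis state of one chain that has ones at $j_1<\dots<j_k$ with $e_{j_1}\wedge\dots\wedge e_{j_k}$. Then (\ref{chain}) is the derivation induced by $(\mu/r)(E+E^\dagger)$, where $Ee_{j+1}=\sqrt{j(2r-j)}\,e_j$ and $Ee_1=0$. The matrices $E$ and $E^\dagger$ generate the irreducible representation of $\mathfrak{sl}_2$ on $\C^{2r}$, in which $e_j$ has weight $2r+1-2j$. The evolution of the chain represents the matrix
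\begin{equation}\label{sl2}
 \begin{pmatrix}\cosh\varphi&\sinh\varphi\\ \sinh\varphi&\cosh\varphi\end{pmatrix},\qquad\varphi=\mu t/r .
\end{equation}

The vector $v=e_1\wedge\dots\wedge e_r$ is a highest weight vector of weight $r^2$. It generates a unitary copy of $\mathrm{Sym}^{r^2}\C^2$, with lowest weight vector $v'=e_{r+1}\wedge\dots\wedge e_{2r}$. The image $\psi$ of $v$ under the evolution therefore satisfies
\[
 |\langle v,\psi\rangle|=|\cosh\varphi|^{r^2},\qquad|\langle v',\psi\rangle|=|\sinh\varphi|^{r^2},\qquad\|\psi\|^2=\big(|\cosh\varphi|^2+|\sinh\varphi|^2\big)^{r^2}.
\]

Moreover, $\psi$ is a wedge product of $r$ vectors. By the CS decomposition \cite{bhatia}, $\psi/\|\psi\|$ equals $\bigwedge_{j=1}^r(\cos\vartheta_j\,p_j+\sin\vartheta_j\,q_j)$ up to a phase. Here $0\le\vartheta_j\le\pi/2$, and $(p_j)$ and $(q_j)$ are orthonormal bases of the two halves of $\C^{2r}$. Each of the $2^r$ Schmidt coefficients of $\psi$ is thus at least
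\[
 \|\psi\|\prod_j\cos\vartheta_j\sin\vartheta_j=\frac{|\langle v,\psi\rangle\langle v',\psi\rangle|}{\|\psi\|}\ge\Big(\frac{|t|}{2r}\Big)^{r^2}
\]
for large $r$.

Now apply $Z$ and $Z'$ to the product vector that equals $v$ on every chain. The first image has $2^{r^D}$ Schmidt coefficients, each at least $(|t|/2r)^{r^{D+1}}$, and the second has smaller rank. Hence $\|Z-Z'\|_2\ge(|t|/2r)^{r^{D+1}}$. The claim follows from $\|Z\|_1\le(2\e^{|t|})^{2r^D}$.
\end{proof}

\subsection{The lower bound}

The error $\delta$ on one block is very small, but it accumulates over many blocks.

\begin{proposition}\label{lower}
Let $D\ge1$, $d=2$ and $\e^{-n}\le\varepsilon\le1/5$. Let $t\ne0$ be real, with $q=1$, or imaginary, with $q=\infty$. In each of the following cases there is a nearest-neighbor Hamiltonian (\ref{ham}) such that every PEPO $X$ with $\|X-\e^{tH}\|_q\le\varepsilon\|\e^{tH}\|_q$ obeys the stated bound, where $c=c(D)>0$.
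\begin{itemize}
\item[(a)] If $n\ge n_0(D,t)$, then $\log\chi\ge c\,(L/\log L)^{1/(D+1)}$.
\item[(b)] If $t$ is imaginary and $2\le|t|\le\ell/2$, then $\log\chi\ge c\,|t|$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Put $r=\lfloor\frac14(L/\log L)^{1/(D+1)}\rfloor$ and $\mu=1$. By (\ref{range}), $2r\le\ell$. We can therefore place $N\ge n/(4r)^D$ disjoint blocks in $\Lambda$, and we let $H$ be the sum of their Hamiltonians. For large $n$, Lemma \ref{block} applies. Since $\log(1/\delta)\le L/8$, we also have for large $n$
\begin{equation}\label{big}
 \delta\sqrt N/\varepsilon\ge\e^{3L/8}(4r)^{-D/2}>4 .
\end{equation}

At most $2Dr^{D-1}$ edges leave the left half of a block. The operator Schmidt rank of $X$ between this cube and the rest of $\Lambda$ is thus at most $\chi^{2Dr^{D-1}}$. For the $j$-th block, let $\mathcal V_j$ be the span of the Schmidt factors on the cube and of their adjoints. Let $\mathcal W_j$ be the tensor product of $\mathcal V_j$ with all matrices on the right half. Then $X$ lies in the tensor product of $\mathcal W_j$ with all matrices outside the block.

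Suppose that $2\chi^{2Dr^{D-1}}<2^{r^D}$. By Lemma \ref{block}, the Hilbert--Schmidt distance from $Z$ to each $\mathcal W_j$ is at least $\delta\|Z\|_1\ge\delta\|Z\|_2$.

If $t$ is imaginary, then $\e^{tH}$ is unitary, and so $\|X-\e^{tH}\|_2\le\varepsilon\|\e^{tH}\|_2$. The orthogonal projections onto the spaces $\mathcal W_j$ act on different tensor factors and fix $X$. Their product multiplies $\|\e^{tH}\|_2^2$ by at most $(1-\delta^2)^N$. Hence $1-\varepsilon^2\le(1-\delta^2)^N$. This implies $N\delta^2\le2\varepsilon^2$, contrary to (\ref{big}).

If $t$ is real, divide $X$ and $\e^{tH}$ by $\tr\e^{tH}$. The latter becomes a product state $\rho$ with factors $\rho_j=Z/\|Z\|_1$ on the blocks, and $\|X-\rho\|_1\le\varepsilon$. Put $y=\min(1,\delta\sqrt N)$. The component of $\rho_j$ orthogonal to $\mathcal W_j$ is Hermitian and has Hilbert--Schmidt norm at least $\delta$. So it has a real multiple $O_j$ with $\|O_j\|\le1$ and $\tr(O_j\rho_j)=y/\sqrt N$.

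The partial trace of $O_jX$ over the $j$-th block vanishes. Consequently the matrix $T=\prod_j(I+\mathrm i\,O_j/\sqrt N)$ satisfies
\[
 \|T\|\le\sqrt\e,\qquad\tr(TX)=\tr X,\qquad\tr(T\rho)=(1+\mathrm i\,y/N)^N .
\]
The last number has modulus at least 1 and argument between $\pi y/4$ and $y$. Its imaginary part is therefore at least $\sin(\pi y/4)\ge y/\sqrt2$, and
\[
 y/\sqrt2\le|\tr(T\rho)-1|=\big|\tr\big((T-I)(\rho-X)\big)\big|\le(1+\sqrt\e)\,\varepsilon .
\]
Thus $y\le4\varepsilon<1$, again contrary to (\ref{big}).

In both cases we conclude that $2\chi^{2Dr^{D-1}}\ge2^{r^D}$, whence $\log_2\chi\ge(r-1)/(2D)$.

(b) Use a single block, with $r=\lfloor2|t|/\pi\rfloor$ and $\mu=\pi r/(2|t|)$. Then $\varphi=\pm\mathrm i\pi/2$ and the matrix (\ref{sl2}) is antidiagonal. So $Z$ sends each basis state to its mirror image, up to a phase. It follows that $\e^{tH}$ has exactly $4^{r^D}$ nonzero operator Schmidt coefficients between the left half and the rest of $\Lambda$, all equal. A relative Hilbert--Schmidt error $\varepsilon$ requires rank at least $(1-\varepsilon^2)4^{r^D}\ge2^{r^D}$. Hence $\log_2\chi\ge r/(2D)$.
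\end{proof}

\section{Concluding remarks}

Propositions \ref{upper} and \ref{lower} determine the worst-case bond dimension of Gibbs states at any fixed $\beta>0$:
\[
 c\,\Big(\frac L{\log L}\Big)^{1/(D+1)}\le\log\chi\le C_\beta\,L^{1/(D+1)}\log^2L,\qquad L=\log(n/\varepsilon).
\]
For propagators, rescaling $H$ makes part (a) of Proposition \ref{lower} uniform in $|t|\ge1$. The worst-case value of $\log\chi$ is then $|t|+L^{1/(D+1)}$ up to logarithmic factors, for large $n$ and $2\le|t|\le\ell/2$.

The exponent has the same origin in both bounds. A cube of side $r$ can become entangled with its surroundings at full rank through terms of order $r^{D+1}$, and this rank must pass through about $r^{D-1}$ edges.

Several questions remain. We have not determined the logarithmic factors, nor the best dependence on $\beta$ at low temperature, which on chains is known to be sublinear \cite{kaa}. Our tensors are not translation invariant even when $H$ is. Finally, the result concerns the size of the representation. It does not provide an efficient way of contracting it, which for $D\ge2$ is a separate problem.

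\end{document}
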